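\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\declaretheorem[name=Theorem,numberwithin=section]{thm}
\declaretheorem[name=Corollary,sibling=thm]{cor}
\declaretheorem[name=Proposition,sibling=thm]{prop}
\declaretheorem[name=Lemma,sibling=thm]{lem}
\declaretheorem[name=Definition,sibling=thm,style=definition]{defn}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Mgnb}{\overline{\mathcal{M}}_{g,n}}
\newcommand{\Eff}{\overline{\operatorname{Eff}}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ii}{\sqrt{-1}}

\title{A continuum of extremal rays in the pseudo-effective cone of $\overline{\mathcal{M}}_{g,n}$}
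\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $g\geq 2$ and $n\geq 2$ we find an explicit $(n-1)$-dimensional family of rigid extremal rays in the pseudo-effective cone of $\overline{\mathcal{M}}_{g,n}$. For $5\leq g\leq 9$ we also show that five marked points, and four if $g=8$, suffice for infinitely many rigid extremal prime divisors.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Integer weights on the marked points of a complex curve single out a line bundle, and hence a section of a universal Picard variety over $\mathcal M_{g,n}$. The strata of differentials and the double ramification loci are the places where this line bundle is canonical or trivial. Asking instead that it lie on the theta divisor gives effective divisors, and these have been a main source of information on the pseudo-effective cone $\Eff(\Mgnb)$.

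Chen and Coskun \cite{CC} obtained in this way infinitely many extremal divisors in $\Mb_{1,n}$ for $n\geq3$. Mullane \cite{Mu1} proved that for $g\geq2$ and $n\geq g+1$ infinitely many of the divisors $D^n_{\underline d,1^{g-1}}$, on which $\sum d_ip_i$ is effective, are rigid and extremal. With fewer points, Farkas and Verra \cite{FV1,FV2} found finitely many extremal divisors for $g-2\leq n\leq g$. Mullane \cite{Mu2} later showed that $\Eff(\Mgnb)$ is not polyhedral for any $g\geq2$ and $n\geq2$. His argument takes place in the dual cone. It shows that there are infinitely many extremal rays but does not identify them. We identify a continuum of them throughout this range.

For $a\in\RR^n$ put $k=\sum a_i/(2g-2)$ and $a_S=\sum_{i\in S}a_i$, and define
\begin{equation}\label{eq:Q}
Q_a=\sum_{i=1}^n(a_i^2+2ka_i)\psi_i-k^2(12\lambda-\delta)-\sum_{h,S}\bigl(a_S-(2h-1)k\bigr)^2\delta_{h:S}.
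\end{equation}
Here $\delta$ is the total boundary and each separating boundary divisor occurs once in the last sum. This class, studied by Hain \cite{Ha} and by Grushevsky and Zakharov \cite{GZ}, measures the N\'eron--Tate height of $\sum a_ip_i-kK_C$. It is also a limit of the divisors above. For integral $a$ with $k=0$, the class formula recalled in \cite[\S3]{Mu1} gives $Q_a=\lim 2N^{-2}D^n_{\underline d+Na,1^{g-1}}$.

The moving curves of \cite{Mu1} are fibres of maps from $C^{g+1}$ to the Jacobian of a fixed curve, and this is why $g+1$ points are needed there. We let the curve vary, and use the top Chern class $\lambda_g$ of the Hodge bundle to discard the curves that are not of compact type. For an ample class $A$ set
\[
B_a=\lambda_g\cdot Q_a^{\,g}\cdot A^{g+n-4}.
\]
Up to a constant, $\lambda_gQ_a^g$ is the product of $\lambda_g$ with a double ramification cycle, familiar from Buryak's work \cite{Bu}.

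\begin{restatable}{thm}{moving}\label{thm:moving}
Let $g\geq2$ and $n\geq2$, and let $a\in\RR^n$ have at least two non-zero entries. Then $B_a$ is a non-zero curve class that is non-negative on $\Eff(\Mgnb)$, and $B_a\cdot Q_a=0$.
\end{restatable}

A pseudo-effective class is \emph{rigid} if it contains only one closed positive current. By describing all such currents of degree zero on $B_a$ we obtain our main result.

\begin{restatable}{thm}{extremal}\label{thm:extremal}
Let $g\geq2$ and $n\geq2$. For every $a\in\RR^n$ with at least two non-zero entries, $Q_a$ is rigid and spans an extremal ray of $\Eff(\Mgnb)$. Non-proportional vectors $a$ give different rays.
\end{restatable}

\begin{cor}
For $g\geq2$ and $n\geq2$ the cone $\Eff(\Mgnb)$ has uncountably many extremal rays, infinitely many of which are rational.
\end{cor}

To our knowledge the uncountability is new even for $n\geq g+1$. The bound $n\geq2$ cannot be lowered uniformly in $g$, since $\Eff(\Mb_{2,1})$ is polyhedral \cite{Ru}.

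The unique current in $Q_a$ is smooth on $\mathcal M_{g,n}$, so these rays contain no effective divisor. One may still ask for infinitely many extremal \emph{prime divisors} when $n\leq g$. We do not settle this in general, but a second method gives the following.

\begin{restatable}{thm}{lowgenus}\label{thm:low}
If $5\leq g\leq9$ and $n\geq5$, or if $(g,n)=(8,4)$, then $\Mgnb$ contains infinitely many rigid prime divisors spanning distinct extremal rays of $\Eff(\Mgnb)$.
\end{restatable}

The proof recovers a K3 or del Pezzo surface from the curve and some of its marked points, and lets the other points move on this surface. Marking a curve on a K3 surface by its intersection with a rational curve is an idea of Hassett and Tschinkel \cite{HT}. The Hilbert square of a K3 surface was used by Braun \cite{Br}, in a different way, to find infinitely many extremal divisors in $\Mb_{0,7}$. The proof of Theorem \ref{thm:low} occupies \S\ref{sec:low} and is independent of the earlier sections.

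\section{Preliminaries}
\subsection{Divisor theory on $\Mgnb$}\label{sec:div}
We use the notation of \cite{Mu1}. For $g\geq3$ the classes $\lambda$, $\psi_i$, $\delta_0$ and $\delta_{h:S}$ form a basis of $N^1(\Mgnb)$. For $g=2$ we obtain a basis by omitting
\[
\lambda=\tfrac1{10}\delta_0+\tfrac15\textstyle\sum\delta_{1:S}.
\]
The divisor $H\subset\Mb_{2,2}$ on which $p_1+p_2$ is canonical has class $\psi_1+\psi_2-\lambda-3\delta_{0:\{1,2\}}-\delta_{1:\emptyset}$; see \cite[\S2]{Mu2}.

By \cite{BP} there is a smooth connected projective variety $X$ with a finite surjective map to $\Mgnb$ that is \'etale over the stack $\mathcal M_{g,n}$. We work on $X$ and keep the same letters for pulled back classes. In particular, rigidity refers to currents on $X$. Let $X^\circ\subset X^{ct}$ be the loci of smooth curves and of curves of compact type, and write $\Delta_0=X\setminus X^{ct}$. Fix a K\"ahler form $\eta$ on $X$ of class $A$.

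\subsection{Positive currents}\label{sec:currents}
All currents are of type $(1,1)$. We need three standard facts \cite{De1,De2}.
\begin{enumerate}
\item A class in $N^1(X)$ is pseudo-effective if and only if it contains a closed positive current. Every closed positive current with class in $N^1(X)$ is a weak limit of effective $\RR$-divisors.
\item The part of a closed positive current carried by a proper algebraic subset is an effective $\RR$-divisor. It does not involve a prime divisor near whose general point the local potentials are bounded.
\item A plurisubharmonic function extends across an analytic subset if it is locally bounded above near this subset, or if the subset has codimension at least two.
\end{enumerate}

\subsection{The Hodge bundle}\label{sec:hodge}
The class $\lambda_g$ vanishes on every subvariety of $\Delta_0$. Indeed, after a finite cover, the residue at a non-separating node gives a trivial quotient of the Hodge bundle.

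The Hodge metric is smooth on $X^{ct}$. Let $c_g$ be its top Chern form. Suppose that $Y\to X$ is a morphism from a smooth projective variety, and that the preimage of $\Delta_0$ is a normal crossing divisor. Then the pullback of $c_g$ is integrable on $Y$ and represents $\lambda_g$ \cite[Corollary 5.23]{CKS}.

The cotangent space of $X^\circ$ at $(C,p_1,\dots,p_n)$ is $H^0(2K_C+\sum p_i)$. Let $\omega_1,\dots,\omega_g$ be a unitary basis of $H^0(K_C)$. Up to a non-zero constant, the derivative of the Hodge structure along a tangent vector $v$ is
\begin{equation}\label{eq:period}
\omega_j\longmapsto\sum_l\langle v,\omega_j\omega_l\rangle\,\overline\omega_l .
\end{equation}

\begin{lem}\label{lem:chern}
Let $\gamma$ be the standard Gaussian measure on $H^0(K_C)$. Up to a positive constant,
\[
c_g=\int_{H^0(K_C)}\ \bigwedge_{j=1}^g\ii\,(u\omega_j)\wedge\overline{(u\omega_j)}\ d\gamma(u),
\]
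where the quadratic differentials $u\omega_j$ are regarded as cotangent vectors. In particular $c_g$ is a positive form on $X^{ct}$.
\end{lem}

\begin{proof}
By \eqref{eq:period} and Griffiths' curvature formula, $c_g$ is a positive multiple of the determinant of the matrix of $2$-forms $\ii\sum_l(\omega_l\omega_i)\wedge\overline{(\omega_l\omega_j)}$. Write $u=\sum u_l\omega_l$ and expand the integral using
\[
\int u_{l_1}\cdots u_{l_g}\overline u_{m_1}\cdots\overline u_{m_g}\,d\gamma=\sum_{\sigma\in S_g}\prod_j\delta_{l_j,m_{\sigma(j)}}.
\]
Reordering the antiholomorphic factors by $\sigma$ contributes the sign of $\sigma$, and we obtain this determinant. Positivity passes from $X^\circ$ to $X^{ct}$ by continuity.
\end{proof}

\section{Divisor classes from the Abel--Jacobi map}
Let $\JJ\to X^{ct}$ be the relative Jacobian, and let $\mathcal P$ be the pullback of the Poincar\'e bundle by the graph of the principal polarisation. It is symmetric, trivial on the zero section, and of class $2\Theta$ on each fibre. Locally on the base, $\JJ$ is a product with the real torus $H_1(C,\RR)/H_1(C,\ZZ)$. The projection to this torus is the \emph{Betti map}. Its fibres are complex submanifolds. The canonical metric on $\mathcal P$ has semipositive Chern form $\beta_\JJ$, which is the pullback by the Betti map of a constant symplectic form $\beta_0$, namely twice the polarisation.

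Let $\Lambda\subset\ZZ^n$ be the finite index subgroup on which $k$ is an integer. For $a\in\Lambda$ consider $\OO(\sum a_ip_i)\otimes\omega^{-k}$ on the universal curve. Over $\Delta_{h:S}$ it has degree $w=a_S-(2h-1)k$ on the component of genus $h$ marked by $S$. Twisting by $w$ times this component, for each separating boundary divisor, gives a line bundle $L_a$ of multidegree zero on all curves of compact type. It defines a section $s_a:X^{ct}\to\JJ$, additive in $a$. Mumford's formula $\langle\omega,\omega\rangle=12\lambda-\delta$ shows that the dual of the Deligne pairing $\langle L_a,L_a\rangle$ has class \eqref{eq:Q}. We use two known results.
\begin{enumerate}
\item The dual of $\langle L_a,L_a\rangle$ restricts to $s_a^*\mathcal P$ on $X^{ct}$, and its canonical metric extends continuously over the general point of each component of $\Delta_0$ \cite{Ha,HJ,BHJ}.
\item We have $c_1(\mathcal P)^{g+1}=0$ in the rational Chow ring of $\JJ$. This follows from \cite{DM}, since multiplication by $N$ acts on this class by $N^{2g+2}$, while its eigenvalues are $N^i$ with $i\leq2g$.
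\end{enumerate}

Let $b_a$ be a local lift to $H_1(C,\RR)$ of the composition of $s_a$ with the Betti map. Its differential is additive in $a$, so we may define $b_a$ for all $a\in\RR^n$ by linearity. The differential $db_a$ is complex linear as a map to the tangent space $H^0(K_C)^\vee$ of the Jacobian. Hence
\[
\beta_a=b_a^*\beta_0
\]
is a smooth closed semipositive $(1,1)$-form on $X^{ct}$. It depends quadratically on $a$.

\begin{prop}\label{prop:class}
For every $a\in\RR^n$ the extension of $\beta_a$ by zero is a closed positive current on $X$ of class $Q_a$. Moreover $\lambda_gQ_a^{g+1}=0$.
\end{prop}

\begin{proof}
Write $a\otimes a$ as a real combination of tensors $a'\otimes a'$ with $a'\in\Lambda$. The same combination of canonical metrics is a metric on an $\RR$-line bundle of class $Q_a$. Its Chern form on $X^{ct}$ is $\beta_a$, so its local weights are plurisubharmonic there. They are continuous outside a subset of codimension two. By \S\ref{sec:currents} they extend to $X$, and the resulting current has no mass on $\Delta_0$.

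For $a\in\Lambda$ the cycle class $Q_a^{g+1}$ is supported on $\Delta_0$, so its product with $\lambda_g$ vanishes. This identity is polynomial in $a$ and therefore holds on $\RR^n$.
\end{proof}

From now until the end of \S\ref{sec:rays}, the vector $a$ has at least two non-zero entries. Let $U\subset X^\circ$ be the Zariski open set on which
\begin{itemize}
\item the points $p_i$ with $a_i\neq0$ impose at least two conditions on $|K_C|$, and
\item if $k\neq0$, no holomorphic differential has divisor $\sum(a_i/k)p_i$.
\end{itemize}
Each condition fails in codimension at least $g-1$. So $X^\circ\setminus U$ contains a divisor only if $g=2$ and exactly two entries of $a$ are non-zero. In that case it is the preimage of $H$.

The fibres of $b_a$ are the leaves of foliations studied by Veech \cite{Ve} and by Grushevsky and Krichever \cite{GK}. We need their conormal spaces. Let
\[
\nu:H^0(K_C)\longrightarrow H^0(2K_C+\textstyle\sum p_i)
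\]
be the transpose of $db_a$, and let $N$ be its image.

\begin{lem}\label{lem:conormal}
At every point of $U$ we have $\dim N=g$ and $\dim\bigl(N\cap H^0(2K_C)\bigr)\leq g-2$. In particular $b_a$ is a submersion on $U$.
\end{lem}

\begin{proof}
First let $a\in\Lambda$, and let $\nabla$ be the flat unitary connection on $L_a|_C$. A local coordinate $z$ gives a meromorphic frame $s=dz^{-k}$, and $\nabla s=h\,dz\otimes s$. The function $h$ is holomorphic apart from simple poles of residue $a_i$ at the $p_i$.

Represent a tangent vector by a cocycle of vector fields $v\,\partial_z$ vanishing at the marked points. The deformation of $L_a|_C$ given by $s_a$ lifts this cocycle by the Lie derivative, which sends $s$ to $-kv's$. The deformation with constant monodromy lifts it by $\nabla$, which sends $s$ to $vhs$. Thus, up to a universal constant, $db_a(v)$ is the class of $-kv'-hv$ in $H^1(\OO_C)$. For a differential $f\,dz$ we have
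\[
(-kv'-hv)f\,dz=v(kf'-hf)\,dz-k\,d(vf),
\]
and the last term has no residues. Hence, up to the same constant,
\[
\nu(f\,dz)=(kf'-hf)\,dz^2 .
\]
Both $k$ and $h$ are additive in $a$, so the formula holds for real $a$.

Suppose that $\nu(f\,dz)=0$ with $f\neq0$. Then $k\neq0$ because $h\neq0$, and $f'/f=h/k$. So $f\,dz$ has divisor $\sum(a_i/k)p_i$, which is excluded on $U$. Finally, $\nu(f\,dz)$ is holomorphic only if $a_if(p_i)=0$ for all $i$. On $U$ these are at least two independent conditions.
\end{proof}

\section{Moving curves}
We compare the class $B_a$ with the positive form
\[
\Omega_a=c_g\wedge\beta_a^{\,g}\wedge\eta^{g+n-4}
\]
on $X^{ct}$. The use of multiplication by large integers to compare $\beta_\JJ$ with a Fubini--Study form follows Dimitrov, Gao and Habegger \cite{DGH}.

\begin{prop}\label{prop:mass}
For each compact $F\subset X^\circ$ there is $\varepsilon>0$ such that every effective $\RR$-divisor $D$ on $X$ satisfies
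\[
B_a\cdot D\ \geq\ \varepsilon^g\int_{D\cap F}\Omega_a\ \geq\ 0 .
\]
\end{prop}

\begin{proof}
Choose $e$ such that $\mathcal P+eA$ is ample on the quasi-projective variety $\JJ$, and embed $\JJ$ in some $\PP^M$ by $r$ times this class. Let $\varphi$ be $1/r$ times the Fubini--Study form. The preimage of $F$ in $\JJ$ is compact, so $\varphi\geq\varepsilon\beta_\JJ$ on it for some $\varepsilon>0$.

We may assume that $D$ is prime. If $D\subset\Delta_0$ both sides vanish. Otherwise take $a'\in\Lambda$, and choose a resolution $Y\to D$ on which $s_{a'}$ extends to a morphism to $\PP^M$ and the preimage of $\Delta_0$ has normal crossings. The form $s_{a'}^*\varphi$ is smooth and semipositive on $Y$, and it is at least $\varepsilon\beta_{a'}$ over $F$. Its class differs from $Q_{a'}+eA$ by a divisor lying over $\Delta_0$. By \S\ref{sec:hodge},
\[
\varepsilon^g\int_{D\cap F}\Omega_{a'}\leq\int_Yc_g\wedge(s_{a'}^*\varphi)^g\wedge\eta^{g+n-4}=\lambda_g(Q_{a'}+eA)^gA^{g+n-4}\cdot D .
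\]
Replace $a'$ by $ma'$, divide by $m^{2g}$ and let $m\to\infty$. This proves the inequality for every vector in $\Lambda$, with the same $\varepsilon$. Both sides are homogeneous polynomials of degree $2g$ in the vector, so the inequality holds for all real vectors.
\end{proof}

The form $\Omega_a$ is strictly positive along the leaves in the following sense.

\begin{lem}\label{lem:positive}
At a point of $U$, every cotangent vector $q\notin N$ satisfies $\ii\,q\wedge\overline q\wedge\Omega_a>0$.
\end{lem}

\begin{proof}
The form $\beta_a^g$ is a positive multiple of $\bigwedge_j\ii\,\nu(\omega_j)\wedge\overline{\nu(\omega_j)}$. By Lemma \ref{lem:chern} it is therefore enough to find $u\neq0$ with
\[
uH^0(K_C)\cap(N+\CC q)=0.
\]
By Lemma \ref{lem:conormal} the space $W=(N+\CC q)\cap H^0(2K_C)$ has dimension at most $g-1$. The addition map $|K_C|\times|K_C|\to|2K_C|$ is finite, so the preimage of $\PP(W)$ has dimension at most $g-2$. It cannot surject onto the first factor $\PP^{g-1}$. Hence a general $u$ has the required property.
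\end{proof}

\moving*

\begin{proof}
Non-negativity follows from Proposition \ref{prop:mass}, and the vanishing from Proposition \ref{prop:class}. Take a divisor $D$ on $X$ that is smooth at a point of $U$, with conormal vector outside $N$. Lemma \ref{lem:positive} and Proposition \ref{prop:mass} give $B_a\cdot D>0$.
\end{proof}

\section{Extremal rays of the pseudo-effective cone}\label{sec:rays}

\begin{prop}\label{prop:currents}
Let $T$ be a closed positive current on $X$ with class in $N^1(X)$. If $B_a\cdot[T]=0$, then $T=c\beta_a+E$, where $c\geq0$ and $E$ is an effective $\RR$-divisor supported on $X\setminus U$.
\end{prop}

\begin{proof}
Write $T$ as a weak limit of effective $\RR$-divisors $D_j$. Then $B_a\cdot D_j\to0$. For every smooth function $\chi\geq0$ with compact support in $U$, Proposition \ref{prop:mass} gives
\[
\int\chi\,T\wedge\Omega_a=\lim_j\int_{D_j}\chi\,\Omega_a=0.
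\]
The current $T$ is the product of its trace measure with a measurable field of semipositive forms $\ii\sum q_j\wedge\overline q_j$. By Lemma \ref{lem:positive}, all $q_j$ lie in $N$ almost everywhere on $U$. So the contraction of $T$ with any vector field tangent to the fibres of $b_a$ is zero.

Choose a real product chart in $U$ with coordinates $(y,t)$ in which $b_a(y,t)=y\in\RR^{2g}$. Then $T=\sum T_{ij}\,dy_i\wedge dy_j$, and $dT=0$ shows that the coefficients do not depend on $t$. Thus
\[
T=\tau(y)\,\mu
\]
for a positive measure $\mu$ in the variable $y$ and a measurable function $\tau$ with values in $\bigwedge^2H^1(C,\RR)$. Since $T$ has type $(1,1)$, Fubini's theorem and continuity in $t$ give the following: for $\mu$-almost every $y$, the flat class $\tau(y)$ has type $(1,1)$ on the Jacobian at $(y,t)$ for every $t$.

We claim that such a class is a multiple of $\beta_0$. At a point of the leaf write it as $\ii\sum x_j\,\omega_j\wedge\overline\omega_j$, with $x_j$ real and $\omega_j$ a unitary basis. The derivative of its $(0,2)$-part vanishes along every vector $v$ tangent to the leaf. By \eqref{eq:period} this says
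\[
\sum_{j,l}x_j\langle v,\omega_j\omega_l\rangle\,\overline\omega_l\wedge\overline\omega_j=0,
\qquad\text{that is,}\qquad (x_j-x_l)\langle v,\omega_j\omega_l\rangle=0 .
\]
So $\omega_j\omega_l\in N$ whenever $x_j\neq x_l$. If the $x_j$ are not all equal, we obtain a splitting $H^0(K_C)=V_1\oplus V_2$ into non-zero subspaces with $V_1V_2\subset N\cap H^0(2K_C)$. Multiplication is then a finite map from $\PP(V_1)\times\PP(V_2)$, of dimension $g-2$, to $\PP(N\cap H^0(2K_C))$. This contradicts Lemma \ref{lem:conormal} and proves the claim.

Hence $T=\mu'\beta_0$ for a measure $\mu'$ in $y$, and $d\mu'\wedge\beta_0=0$. Since $g\geq2$, the wedge product with a symplectic form on $\RR^{2g}$ is injective on $1$-forms. So $\mu'$ is constant. As $U$ is connected, $T=c\beta_a$ on $U$ for a single $c\geq0$. The rest of $T$ is an effective $\RR$-divisor by \S\ref{sec:currents}.
\end{proof}

\begin{lem}\label{lem:noteff}
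No non-zero effective $\RR$-divisor supported on $X\setminus U$ has class in $\RR Q_a$.
\end{lem}

\begin{proof}
The class of such a divisor would be a positive multiple of $Q_a$, since $Q_a$ is pseudo-effective. Push it forward to $\Mgnb$. We first note that $Q_a$ is not a combination of boundary classes. For $g\geq3$ its coefficient of $\lambda$ is non-zero if $k\neq0$, and some coefficient of $\psi_i$ is non-zero if $k=0$. For $g=2$ the coefficients of the $\psi_i$ have sum $\sum a_i^2+4k^2>0$.

There remains the case $g=2$ and $a=(a_1,a_2,0,\dots,0)$, in which $Q_a-tH$ would be an effective combination of boundary divisors for some $t$. Comparing coefficients of $\psi_1$ and $\psi_2$ gives
\[
t=2a_1^2+a_1a_2=2a_2^2+a_1a_2.
\]
After scaling, $(a_1,a_2,t)$ is $(1,-1,1)$ or $(1,1,3)$. In both cases the coefficient of $\delta_{1:\{1\}}$ in $Q_a-tH$, in the basis of \S\ref{sec:div}, is $-4/5$. This is a contradiction.
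\end{proof}

\extremal*

\begin{proof}
The class $Q_a$ is pseudo-effective by Proposition \ref{prop:class}. Suppose that $Q_a=\alpha_1+\alpha_2$ with $\alpha_i$ pseudo-effective, and let $T_i$ be any closed positive current of class $\alpha_i$. Theorem \ref{thm:moving} gives $B_a\cdot\alpha_i=0$, so $T_i=c_i\beta_a+E_i$ by Proposition \ref{prop:currents}. Then $E_1+E_2$ has class $(1-c_1-c_2)Q_a$, and it is zero by Lemma \ref{lem:noteff}. Thus $\alpha_i=c_iQ_a$, which proves extremality. Taking $\alpha_2=0$ shows that $\beta_a$ is the only closed positive current in $Q_a$.

Finally, restrict $Q_a$ to the fibre of $\Mgnb\to\Mb_g$ over a general curve $C$, which is a blow-up of $C^n$. For $a\in\Lambda$ we get the pullback of $2\Theta$ under $(p_i)\mapsto\sum a_ip_i-kK_C$. Its K\"unneth components are fixed non-zero classes multiplied by the numbers $a_ia_j$. This description is polynomial in $a$, so it holds for real $a$. Hence the ray of $Q_a$ determines $a$ up to a scalar.
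\end{proof}

\section{Rigid divisors in low genus}\label{sec:low}
In this section $S$ denotes a surface and $H$ a hyperplane class.

\subsection{Negative divisors}
We consider normal $\QQ$-factorial projective varieties with $\Pic\otimes\RR=N^1$. Call a prime divisor $D$ \emph{negative} if some linear form $\ell$ on $N^1$ is negative on $D$ and non-negative on every other prime divisor. A covering curve of negative degree provides such a form.

\begin{lem}\label{lem:neg}
A negative divisor is rigid and extremal, and it is the only prime divisor on its ray. If $f:Y'\to Y$ is a surjective morphism and $\Gamma\subset Y$ is negative, then some negative divisor of $Y'$ maps onto $\Gamma$.
\end{lem}

\begin{proof}
We have $\Eff=\RR_{\geq0}D+\mathcal K$, where $\mathcal K$ is the closed cone generated by the other prime divisors. If $D=tD+\alpha$ with $\alpha\in\mathcal K$, then $\ell$ gives $t\geq1$, and an ample class gives $\alpha=0$. So $D$ is extremal, and every effective divisor on its ray is a multiple of $D$.

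Now let $\ell$ be a form for $\Gamma$, let $A$ be very ample on $Y'$, and put $\ell'(D)=\ell\bigl(f_*(D\cdot A^{\dim Y'-\dim Y})\bigr)$. Cutting by general members of $|A|$ shows that $\ell'$ is negative on the prime divisors $D_1,\dots,D_s$ that map onto $\Gamma$, and non-negative on all others. Some extremal ray has $\ell'<0$, and it must be spanned by one of these, say $D_1$. No other $D_i$ lies on this ray. Otherwise multiples of the two would span a pencil whose general member contains no $D_j$, contradicting $\ell'<0$. So $D_1$ is outside the closed cone generated by the other prime divisors, and a separating form exists.
\end{proof}

\subsection{Surface models}
Consider a smooth projective family of surfaces $S$ over a smooth irreducible base $Z$. Suppose that it carries a line bundle $L$ of sectional genus $g$ and smooth rational curves $A_i\subset S$. Put
\[
d_i=L\cdot A_i,\qquad d=\textstyle\sum d_i,\qquad \mathfrak S=\prod S_{d_i},\qquad r=\dim|L|.
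\]
Let $P\to Z$ be the bundle with fibres $|L|$. Marking $C\in|L|$ by the divisors $C\cap A_i$ gives a rational map $\mu:P\dashrightarrow\Mb_{g,d}/\mathfrak S$.

\begin{defn}\label{def:model}
The family is a \emph{surface model} if the following hold.
\begin{enumerate}
\item[(i)] $H^1(\OO_S)=H^0(T_S)=0$, $L$ is very ample, and $K_S+L$ is globally generated.
\item[(ii)] The map $\mu$ is dominant. If two points in a suitable dense open set $P'\subset P$ have the same image, the isomorphism of marked curves extends to an isomorphism of the surfaces respecting the $A_i$.
\item[(iii)] $13\lambda_S-2\delta_S+\sigma_S=-r-1$, where
\[
\lambda_S=\chi(\OO_S)+g-1,\quad\delta_S=c_2(S)+L^2+4g-4,\quad\sigma_S=\textstyle\sum(K_S\cdot A_i+d_i+1).
\]
\end{enumerate}
\end{defn}

Let $\mathcal N$ be the smooth stack of irreducible stable curves of genus $g$ with effective divisors $D_i$ of degrees $d_i$ in the smooth locus. Let $P^\circ\subset P$ be the open set of curves that define points of $\mathcal N$.

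\begin{lem}\label{lem:smooth}
For a surface model, after shrinking $Z$, the complement of $P^\circ$ has codimension at least two in each fibre $|L|$, and $\mu:P^\circ\to\mathcal N$ is smooth.
\end{lem}

\begin{proof}
Each singular member of a general pencil in $|L|$ has a single node, which lies on no $A_i$. The node is non-separating because the dualising sheaf is globally generated. This proves the first claim.

The canonical class of $\mathcal N$ is $13\lambda-2\delta_0+\sum c_1(\pi_*(\omega|_{D_i}))$, where $\pi$ is the universal curve. On the pencil, $\lambda$ and $\delta_0$ have degrees $\lambda_S$ and $\delta_S$, and the $i$th summand has degree $(K_S\cdot A_i+2d_i)+(1-d_i)$. By (iii), $K_{|L|}-\mu^*K_{\mathcal N}$ is trivial on $|L|\cap P^\circ$.

Since $\operatorname{Aut}(S)$ is countable, (ii) shows that $\mu$ is generically finite on a general $|L|$. So through a general $z\in Z$ there is a smooth locally closed subvariety over which $\mu$ is \'etale at a general point of $|L_z|$. The Jacobian determinant restricts to a non-zero section of the trivial bundle on $|L_z|\cap P^\circ$. It is therefore nowhere zero there.
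\end{proof}

For $m=1$ let $Y=S$, and for $m=2$ let $Y$ be the blow-up of $S\times S$ along the diagonal. A family of prime divisors $\Gamma_z\subset Y_z$ over a dense open subset of $Z$ is \emph{intrinsic} if it is respected by all isomorphisms between the data $(S,L,A_i)$.

\begin{prop}\label{prop:transfer}
Suppose that a surface model has infinitely many intrinsic families whose very general member is negative. Then $\Mgnb$ has infinitely many negative divisors for $n\geq d+m$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:neg} it suffices to treat $M=\Mb_{g,d+m}/\mathfrak S$. Let $W_z\subset|L_z|\times Y_z$ consist of the pairs in which the curve contains the corresponding subscheme of length $m$. It is a projective bundle over $Y_z$. Let $W\to Z$ be the total space.

Outside codimension two, at most two of the $d+m$ points collide and none is a node. So Lemma \ref{lem:smooth} gives a dominant equidimensional morphism $\rho:W^\circ\to M$, on an open set whose complement has codimension at least two in a general $W_z$.

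Let $\Gamma$ be one of the families and $\widetilde\Gamma\subset W^\circ$ its preimage. This prime divisor dominates $P$, since it is not pulled back from $|L|$. By (ii) and intrinsicness, over $P'$ it is a union of fibres of $\rho$. Hence the closure $D$ of its image is a prime divisor, and $D$ dominates $\Mb_{g,d}/\mathfrak S$.

We claim that $\rho^{-1}(D)=\widetilde\Gamma$. Each component of $\rho^{-1}(D)$ dominates $D$, by equidimensionality. If it did not dominate $P$, it would be the preimage of a divisor of $P$ dominating $\Mb_{g,d}/\mathfrak S$, and its image would be dense in $M$. So it has points over $P'$, and it equals $\widetilde\Gamma$. In particular different $\Gamma$ give different $D$.

For very general $z$, the divisor $\widetilde\Gamma_z\subset W_z$ is negative by Lemma \ref{lem:neg}. Compose its linear form with the pullback $N^1(M)\to N^1(W_z)$. The result is negative on $D$. Any other prime divisor of $M$ pulls back, for general $z$, to an effective divisor not containing $\widetilde\Gamma_z$. There are only countably many classes of prime divisors, so a very general $z$ works for all of them. Hence $D$ is negative.
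\end{proof}

The five models constructed below have the following invariants, so each satisfies (iii).
\[
\begin{array}{c|cc|cccc}
g&d&m&\lambda_S&\delta_S&\sigma_S&r\\\hline
5&3&2&5&40&4&10\\
6&3&2&6&47&3&12\\
7&4&1&8&60&8&7\\
8&3&1&9&66&7&7\\
9&3&2&10&72&4&9
\end{array}
\]

\subsection{K3 surfaces}
For $g=7,8,9$ let $V$ be $OG(5,10)\subset\PP^{15}$, $Gr(2,6)\subset\PP^{14}$, $LG(3,6)\subset\PP^{13}$ respectively, with the action of $G=\mathrm{Spin}_{10}$, $\mathrm{SL}_6$, $\mathrm{Sp}_6$. Mukai \cite{Mk1,Mk2,Mk3} proved that a general canonical curve of genus $g$ is a linear section of $V$, and that every isomorphism between two general such sections comes from $G$.

We give an irreducible $G$-invariant family of nodal curves $R\subset V$ with two properties.
\begin{enumerate}
\item[(a)] $R=V\cap\langle R\rangle$ as schemes.
\item[(b)] For a general $d$-pointed linear section $C$, exactly one $R$ passes through the points in the way described below and has $\dim\langle C,R\rangle=g$.
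\end{enumerate}

\emph{Genus $9$.} Three general Lagrangians are equivalent to $0$, $I$, $\infty$ in the chart of symmetric matrices. They lie on the twisted cubic $R=\overline{\{tI\}}$, and we take its $G$-orbit. The quadrics defining $V$ restrict on $\langle R\rangle$ to the three quadrics defining $R$, which gives (a). The stabiliser of $R$ is transitive on triples of distinct points of $R$, and the stabiliser $O_3$ of our triple preserves $R$. This gives (b).

\emph{Genus $8$.} Three general points $p_i=[U_i]$ give $\CC^6=U_0\oplus U_1\oplus U_2$. For an isomorphism $\phi_i:U_0\to U_i$, the graphs of the $t\phi_i$ trace a conic $R_i$ through $p_0$ and $p_i$. Take $R=R_1\cup R_2$. Identifying $\CC^6$ with $U_0\otimes\CC^3$, we see that $R$ is a hyperplane section of the Veronese surface $\{U_0\otimes w\}$. The Pl\"ucker quadrics cut out this surface in its span, which gives (a).

The plane of $R_i$ is spanned by $p_0$, $p_i$ and $\phi_i$, viewed in $U_0\otimes U_i$. Modulo the three points, $\langle C\rangle$ is a general $5$-dimensional subspace of $\bigoplus_{i<j}U_i\otimes U_j$. It meets $(U_0\otimes U_1)\oplus(U_0\otimes U_2)$ in a line. We have $\dim\langle C,R\rangle=8$ exactly when $\phi_1$ and $\phi_2$ span the two projections of this line. This gives (b).

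\emph{Genus $7$.} Let $R$ consist of a line $R_0$ and three general lines $R_1,R_2,R_3$ meeting it, with $p_i\in R_i$. Lines in $V$ correspond to isotropic $3$-spaces, so these curves form an irreducible family of dimension $15+3\cdot7=36$.

A splitting $\CC^{10}=\CC^6\perp\CC^4$ gives a Segre variety $\PP^3\times\PP^1$ that is a linear section of $V$. For independent $f_0,\dots,f_3\in\PP^3$ and distinct $s_i\in\PP^1$, take $R_0=\{f_0\}\times\PP^1$ and $R_i=\overline{f_0f_i}\times\{s_i\}$. The $2\times2$ minors cut out this curve in its span $\PP^4$, so (a) holds in general. In this example, if $p_i=[U_i]\in R_i$ are general, then the three spaces $U_0\cap U_i$ are lines that span the $3$-space of $R_0$. For any $R$ in the family, $U_0\cap U_i$ meets this $3$-space, so the same holds for general $R$. Hence the four points determine $R_0$, and then $R=V\cap\langle R_0,p_1,p_2,p_3\rangle$. Since $36+4=\dim V^4$, we obtain (b).

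\smallskip
In each case a general $\PP^g\supset R$ cuts out a smooth K3 surface $S_0$. Smoothness follows from (a): away from $R$ by Bertini, and at the nodes because the embedding dimension is two. Along the rest of $R$ it holds because $\dim V-2$ general sections of the globally generated bundle $N^\vee_{R/V}(1)$ become dependent only in codimension two.

Let $Z$ parametrise these pairs $(R,S_0)$. For $g=7,9$ take $S=S_0$ and $L=H$, and let the $A_i$ be the components of $R$. For $g=8$ let $S$ be the blow-up at $p_0$ with exceptional curve $E$. Take $L=H-E$, and let the $A_i$ be $E$ and the strict transforms of the two conics. Property (b) and Mukai's theorem give (ii).

Since $\mu$ is dominant, the surfaces $S_0$ depend on at least $3g-3+d-r=15,17,18$ moduli. So a very general $S_0$ has Picard rank at most $5,3,2$. The lattice generated by $H$ and the components of $R$ has exactly this rank, and its determinant has absolute value $104,66,41$. For $g=8,9$ this is squarefree, so the lattice is $\Pic(S_0)$. For $g=8$ it follows that a general $S_0$ contains no line. As it is cut out by quadrics, it has no trisecant, and $H-E$ is very ample. The rest of (i) is clear.

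\begin{lem}\label{lem:K3}
For very general $S_0$ there are infinitely many negative divisors on $S_0$ if $g=7,8$, and on the Hilbert square $S_0^{[2]}$ if $g=9$.
\end{lem}

\begin{proof}
We use the intersection form on $\Pic(S_0)$, or the Beauville--Bogomolov form on $\Pic(S_0^{[2]})=\Pic(S_0)\perp\ZZ\xi$, where $\xi^2=-2$. Call a class of square $-2$ a root. The hyperplanes orthogonal to roots divide the positive cone into chambers, permuted transitively by the reflection group. One chamber is the interior of the movable cone. Each of its walls is orthogonal to a prime divisor of negative square, which pairs non-negatively with every other prime divisor. For $S_0$ this is classical, and for $S_0^{[2]}$ see \cite[\S\S5, 6, 9]{Ma}.

Every root is a combination of the roots defining the walls of a given chamber. So it suffices to find an isometry that preserves a chamber and under which some root has infinite orbit.

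For $g=7$ let $e=H-R_1-R_2-R_3$, and for $g=9$ let $e=H-R-2\xi$. Then $e^2=0$. The lattice $e^\perp/e$ has rank $3$ and determinant divisible by $13$, or rank $1$ and determinant divisible by $41$. Root lattices of these ranks have determinant $4$, $6$, $8$ or $2$. Hence some $u\in e^\perp$ with $u^2<0$ is orthogonal to all roots in $e^\perp$. The isometry
\[
t(x)=x+(x\cdot e)u-(x\cdot u)e-\tfrac12u^2(x\cdot e)e
\]
fixes $e$ and these roots. If a positive vector $y$ is orthogonal to a root outside $e^\perp$, the Hodge index inequality gives $y^2\leq2(y\cdot e)^2$. So for general positive $x$ and large $j$, the segment from $x+je$ to $t(x)+je$ meets no wall, and $t$ preserves a chamber. The root $R_1$, respectively $R$, is not orthogonal to $e$ and has infinite orbit.

For $g=8$ the class $h=H+2R_1+2R_2$ has square $22$ and is orthogonal to $R_1$ and $R_2$. Let $v=13h+44R_1$. Then $v^2=-154$, and $v\cdot x$ is divisible by $22$ for all $x$. A root $x$ orthogonal to a positive vector of $v^\perp\otimes\RR$ has $(x\cdot v)^2\leq308$, so it lies in $v^\perp$. The elements of $v^\perp$ are
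\[
2sh+\tfrac12(13s+b)R_1+bR_2,\qquad\text{of square }\tfrac12(7s^2-3b^2),
\]
with $s\equiv b$ modulo $2$. Reduction modulo $3$ shows that none is a root. So the positive cone of $v^\perp\otimes\RR$ lies in one chamber. The form on $v^\perp$ is indefinite and anisotropic, so it has a hyperbolic isometry. A power of this isometry preserves the positive cone and extends to $\Pic(S_0)$ fixing $v$. It preserves the chamber, and $R_1$ has infinite orbit.
\end{proof}

By Lemma \ref{lem:neg}, a very general $Y$ has infinitely many negative divisors. A multiple of the class of any of them is a combination of pullbacks of $L$ and the $A_i$ and, for $m=2$, the exceptional divisor. This multiple has a unique section. By semicontinuity the section is unique over a dense open subset of $Z$, so the divisor belongs to an intrinsic family.

\subsection{Del Pezzo surfaces}
A general canonical curve of genus $6$ is a quadric section of a unique quintic del Pezzo surface $S_0$, which is smooth \cite{SB}. Let $S$ be the blow-up of $S_0$ at three general points, and let the $A_i$ be the exceptional curves.

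A general canonical curve of genus $5$ is the base locus of a net of quadrics. Those containing the line $\overline{p_1p_2}$ form a pencil, which cuts out a quartic del Pezzo surface $S_0$. This is a general pencil containing a line, so $S_0$ is smooth. Let $S$ be the blow-up of $S_0$ at $p_1$ and at a general point $p_3$. Let the $A_i$ be the two exceptional curves and the strict transform of the line.

In both cases $L=-K_{S_0}-K_S$, and (ii) holds by construction. The surface $S$ is a weak del Pezzo surface of degree two. It has no $(-2)$-curve if $g=6$ and exactly one if $g=5$. The system $|-K_S|$ is free, and together with the blow-down it embeds $S$ in $S_0\times\PP^2$. So $L$ is very ample, and (i) holds. The divisors below are defined by relations on curves of genus one, as in \cite{CC}.

\begin{lem}\label{lem:dP}
For $g=5,6$ and $m=2$ there are infinitely many intrinsic families of negative divisors in $Y$.
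\end{lem}

\begin{proof}
Let $\iota$ be the involution of the anticanonical double cover $S\to\PP^2$. Outside a subset of codimension two, a point of $Y$ lies on a unique curve $E\in|-K_S|$. This gives a map to $|-K_S|$ with two-dimensional fibres. The fibre over a smooth $E$ is $\{(x,y)\in E^2\mid y\neq\iota x\}$. The Bertini involution
\[
\theta(x,y)=(x,\,2\iota x-y),
\]
defined by linear equivalence on $E$, is biregular over the locus of smooth $E$.

Over a general point of any component of the discriminant, $E$ is of Kodaira type $I_1$ or $I_2$. By the N\'eron property $\theta$ extends to pairs of smooth points of $E$. It preserves each component of this locus, because the component group has order at most two. So $\theta$ contracts no divisor of $Y$ and is an isomorphism in codimension one. Such maps preserve negativity.

Compose $\theta$ with the exchange of the factors. The composite sends the pair of degree zero classes $(u,w)=(x-y,\iota x-y)$ to $(2w-u,-w)$. So its $j$th power takes the exceptional divisor $\{u=0\}$, which is negative, to the divisor $\{u+2jw=0\}$. These divisors are distinct, and their definition involves only $S$.
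\end{proof}

\lowgenus*

\begin{proof}
By Lemmas \ref{lem:K3} and \ref{lem:dP}, Proposition \ref{prop:transfer} applies to each of the five models. We have $d+m=4$ for $g=8$, and $d+m=5$ otherwise. The resulting negative divisors are rigid and span distinct extremal rays by Lemma \ref{lem:neg}.
\end{proof}

\end{document}
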